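\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\sO}{\mathsf O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\sT}{\mathsf T}
\newcommand{\sE}{\mathsf E}
\newcommand{\sd}{\mathsf d}
\newcommand{\str}{\mathsf s}
\newcommand{\bE}{\mathbb E}
\newcommand{\fc}{\mathfrak c}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\SO}{\mathbf{SO}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}
\title[The obstruction tensor and one-handles]{Vanishing of the ambient obstruction tensor\\ after adding one-handles}
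\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every even dimension $n\ge100$ each closed oriented manifold carries a Riemannian conformal structure with vanishing Fefferman--Graham obstruction tensor, once sufficiently many copies of $S^1\times S^{n-1}$ have been added. The structure has generic conformal holonomy, and it can be chosen to approximate any given conformal class outside a set of small volume. The main tool is a rigidity property of the forces that thin necks exert on a conformal manifold.
\end{abstract}
\maketitle

\section{Introduction}
To a conformal manifold $(M,c)$ of even dimension $n\ge4$ Fefferman and Graham \cite{FG} attach a symmetric tensor $\cO$, the \emph{ambient obstruction tensor}. It has to vanish if there is a smooth ambient metric that is Ricci-flat to all orders. For $n=4$ it is the Bach tensor, and in general it is the gradient of the total $Q$-curvature \cite{GH}. In Riemannian signature the equation $\cO=0$ is elliptic modulo diffeomorphisms. Its solutions, the \emph{obstruction flat} structures, are the natural candidates for a best conformal structure on a closed manifold.

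The classical solutions are explained by \emph{conformal holonomy}. Leistner and Lischewski \cite{LL} proved that the image of $\cO$ lies in the holonomy algebra $\mathfrak{hol}(M,c)\subset\so(n+1,1)$, and that in Riemannian signature every reduction of this algebra forces $\cO=0$. Hammerl \cite{Ham} has since completed much of the local picture in all signatures. However, a Riemannian structure with reduced holonomy contains, locally on a dense open set, an Einstein metric or a special product of Einstein metrics \cite{Arm,AL,GL}. Holonomy therefore says little about the basic global question: \emph{which closed manifolds are obstruction flat?}

In dimension four no topological obstruction is known, see \cite{BD}, and Taubes \cite{Tau} proved that every closed oriented manifold has an anti-self-dual, hence Bach-flat, metric after sufficiently many blow-ups. His proof depends on self-duality, which leaves the positions and sizes of the bubbles free. For the equation $\cO=0$ itself they are not free. Gursky and Viaclovsky \cite{GV} found that a thin neck has an interaction energy given by the scalar product of the Weyl tensors at its ends, and that this obstructs gluing; see also \cite{MM}. In dimensions above four, where self-duality is not available, we know of no analogue of Taubes' theorem for $\cO=0$. We prove one in which the added summand is conformally flat.

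\begin{Theorem}\label{main}
Let $(M,g_0)$ be a closed, connected, oriented Riemannian manifold of even dimension $n\ge100$, and let $\varepsilon_0>0$. Then for some $k$ the manifold
\[M_k=M\,\#\,k\,(S^1\times S^{n-1})\]
carries a smooth Riemannian conformal structure $c$ with the following properties:
\begin{enumerate}
\item the obstruction tensor of $c$ vanishes;
\item $\mathfrak{hol}(M_k,c)=\so(n+1,1)$;
\item there are finitely many disjoint balls in $M$, of radius and total volume less than $\varepsilon_0$, whose complement embeds into $M_k$ in such a way that $c$ is represented there by a metric $\varepsilon_0$-close to $g_0$ in $C^3$.
\end{enumerate}
\end{Theorem}

Thus, in contrast to conformal flatness, obstruction flatness is not restricted by any invariant that is insensitive to one-handles, such as the Pontryagin classes, the $\alpha$-invariant or the simplicial volume. For example, we obtain:

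\begin{Corollary}
Let $n\ge100$ be even. Then there are closed obstruction flat $n$-manifolds with generic conformal holonomy
\begin{enumerate}
\item in every oriented bordism class and every spin bordism class;
\item with fundamental group the free product of any given finitely presented group and a free group;
\item of the form $\Sigma\,\#\,k\,(S^1\times S^{n-1})$, for any homotopy sphere $\Sigma$.
\end{enumerate}
\end{Corollary}

We should say what is not proved. The bound on $n$ comes from crude dimension counts and estimates, and we do not treat low dimensions. We have no bound for $k$, and whether $k=0$ is always possible remains open.

The idea of the proof is as follows. We join $M$ and a large number of spheres, all with generic metrics, by very many thin necks. None of the pieces is close to being obstruction flat. A neck of size $\lambda$ acts on each end as a point source, proportional to $\lambda^2$ times the Weyl tensor at the other end, and we arrange for these sources to cancel $\cO$. A neck is in equilibrium only near a zero critical value of the interaction energy, and then its size reacts to a change of the metrics like a very stiff spring. Our main tool, Proposition \ref{rigid}, says that the system of all these springs is rigid. It gives both the balance of forces and the invertibility of the linearised problem.

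The use of many small summands to cancel curvature is due to Taubes, and the balancing of necks goes back to Kapouleas \cite{Kap}. The equilibrium conditions are second order charges of the kind used in \cite{FMM}. The duality between one-sided rigidity and positive stresses is borrowed from the theory of tensegrities \cite{RW}.

The article is organised as follows. Section \ref{sec:reg} describes the generic metrics that we use, and Section \ref{sec:neck} analyses a single neck. Section \ref{sec:links} proves rigidity and constructs a balanced continuum of necks. In Section \ref{sec:proof} we sample a finite set of necks from it and solve the equation.

\section{The obstruction tensor and regular metrics}\label{sec:reg}
\subsection{Conventions}
Throughout, $n\ge100$ is even. Conformal classes near a metric $g$ are written as $[g(1+u)]$, with $u$ a trace-free symmetric endomorphism field. We denote by $KY$ the trace-free part of $\cL_Yg$ and by $\Delta$ the non-negative connection Laplacian.

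We regard $\cO$ as a tensor density, paired with variations of the metric. It is conformally invariant, trace-free and divergence-free \cite{GH}. We write $\sO(u)$ for the $g$-trace-free part of the obstruction tensor of $g(1+u)$; for small $u$ it vanishes only if $\cO$ does. We normalise $\cO$ so that the principal symbol of the linearisation $\sO'$ is $|\xi|^n$ times the projection onto transverse trace-free tensors. The divergence identity reads
\begin{equation}\label{bianchi}
K^*\sO(u)=\mathsf b(u)\,\sO(u),
\end{equation}
where $\mathsf b(u)$ is a linear first order operator with coefficients $O(|u|+|\nabla u|)$. Every term of $\sO(u)$ contains at most $n$ derivatives in total. Hence $\sO:H^{n+1}\to H^1$ is smooth and weakly sequentially continuous for $|u|\le\frac12$, and the Gagliardo--Nirenberg inequalities give
\begin{equation}\label{tame}
\|\sO(u)-\sO(0)-\sO'u\|_{H^1}\le C\|u\|_{L^\infty}\|u\|_{H^{n+1}}.
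\end{equation}
On a conformally flat background we write $\sO(u)=\sO'u+Q(u,u)+\dots$. There $\sO'$ is formally self-adjoint and $\sO'K=0$.

Let $\cW=\cW(\R^n)$ be the space of algebraic Weyl tensors, and let $\fc=\R\oplus\so(n)$ act on it, with $\R$ acting by scalars. Note that $\dim\cW(\R^{n-2})\ge7n^3$. Let $\mathcal J$ be the vector space of Taylor polynomials of order four of metrics in normal coordinates. An orthonormal frame $x$ determines a jet $j(x)\in\mathcal J$ and the components $W=W(x)\in\cW$ and $Z=Z(x)\in\R^n\otimes\cW$ of the Weyl tensor and of its covariant derivative. They are linear in the quadratic and the cubic part of $j(x)$, respectively. Let $\mathcal B$ be the space of all possible $Z$, and put
\[\sT_x=\{\xi W+Z_v\mid \xi\in\fc,\ v\in\R^n\},\qquad \cN_x=\sT_x^\perp\subset\cW .\]

\subsection{Two pairings}
Let $b$ be a trace-free symmetric field on $\R^n$ that is a homogeneous polynomial of degree $j\le4$, and let $b^-$ be its pull-back under $x\mapsto x/|x|^2$. Then $b^-$ is homogeneous of degree $-j$, and the distribution $\sO'b^-$ is supported at the origin. It pairs non-trivially only with polynomials of degree $j$. We write $W_b$ and $Z_b$ for the values of $W$ and $Z$ that belong to $b$.

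\begin{Lemma}\label{pair}
There are a constant $c_0\neq0$ and an invariant bilinear form $\beta$ on $\mathcal B$ of rank at least $7n^3$ such that $\la\sO'b^-,a\ra=c_0\la W_a,W_b\ra$ for $a,b$ of degree two, and $\la\sO'b^-,a\ra=\frac23c_0\,\beta(Z_a,Z_b)$ for $a,b$ of degree three.
\end{Lemma}
\begin{proof}
The pairing vanishes if $a$ or $b$ is in the image of $K$. Modulo this image a quadratic field is determined by $W$ and a cubic field by $Z$. So we obtain invariant forms on $\cW$ and $\mathcal B$, and the first is a multiple of the scalar product. Now take
\begin{equation}\label{example}
b=V(\cdot,x,\cdot,x)\quad\text{or}\quad b=\la e,x\ra\,V(\cdot,x,\cdot,x),\qquad V\in\cW(e^\perp).
\end{equation}
The entries of $b$ are harmonic and $b(x)x=0$. Hence $b^-=|x|^{-2j}b$ is a non-zero multiple of $b(\partial)\log|x|$ and is divergence-free. Thus $\sO'b^-=\Delta^{n/2}b^-$ is a non-zero multiple of $b(\partial)\delta_0$, and both pairings are definite on these fields.
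\end{proof}

\subsection{Regular metrics}
\begin{Lemma}\label{ranks}
\begin{enumerate}
\item If $0\ne\xi\in\fc$ and $A\in\SO(n)$, then $\xi$ and $1+A$ have rank at least $14n^2$ on $\cW$.
\item Let $q(\nabla)\ne0$ be a homogeneous scalar operator of order one or two. Then $q(\nabla)W$ takes every value in $\cW$ as the cubic, respectively quartic, part of the jet varies.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) Among the weights of $\cW$ are the $16\binom{n/2}4$ weights $\pm e_i\pm e_j\pm e_k\pm e_l$ with distinct indices. If $\xi$ has a scalar part, it is invertible. Otherwise we may assume $e_1(\xi)\ne0$. Then at most one of $\mu\pm e_1$ vanishes on $\xi$, which gives rank at least $8\binom{n/2-1}3$. Next, signed permutations act transitively on these weights, and three of them satisfy $\mu_1+\mu_2=\mu_3$. As $A$ cannot act by $-1$ on all members of such a triple, it differs from $-1$ on at least a third of the weights.

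(2) If $V\in\cW$ annihilates all values, then the polynomial $q(\zeta)V(\cdot,\zeta,\cdot,\zeta)$ vanishes, so $V=0$.
\end{proof}

Let $\mathcal P\subset\cW$ be the cone of all values of the principal symbol of the linearised Weyl tensor at real covectors. It is closed and has dimension at most $n^2$. We call a jet $j(x)$ \emph{regular} if the following open conditions hold:
\begin{enumerate}
\item[(a)] $\xi W+Z_v\notin\mathcal P$ for $(\xi,v)\ne0$;
\item[(b)] if $B\in\mathfrak{gl}(n)$ and $(\sum_jB_{ij}Z_j)_i\in\mathcal B+\R^n\otimes\so(n)W$, then $B$ is scalar;
\item[(c)] $\beta(Z,\cdot)$ is not of the form $Z'\mapsto\la W,Z'_v\ra$;
\item[(d)] for some $P\in\cN_x$, the critical point $x$ of the function $\la W(\cdot),P\ra$ on the frame bundle is non-degenerate.
\end{enumerate}
A metric is \emph{regular} if all its jets are. Then $\cN$ is a vector bundle, by (a).

\begin{Proposition}\label{generic}
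There is a closed semialgebraic set $\cW_0\subset\cW$ of codimension at least $12n^2$ with the following property. Among the jets with a given quadratic part and $W\notin\cW_0$, the non-regular ones have codimension greater than $n$. Consequently, regular metrics are dense on every closed manifold, and every regular jet occurs in a regular metric on $S^n$.
\end{Proposition}
\begin{proof}
Let $\cW_0$ consist of all $W$ such that $\xi W\in\mathcal P$ for some $\xi\ne0$ or $-W\in\SO(n)W$. Lemma \ref{ranks}(1) gives its codimension. Fix $W\notin\cW_0$. The claims for (a) and (c) follow from Lemmas \ref{ranks}(2) and \ref{pair}.

For (b), let $B$ be non-scalar and choose orthonormal $e,f$ with $B_{fe}\ne0$. Let $Z$ belong to the cubic field \eqref{example} with $V\in\cW(\{e,f\}^\perp)$. Every non-zero component of $Z$ has exactly one index $e$ and no index $f$. Skew-symmetrise $BZ$ over its first three indices. The components with first index $f$ and all others orthogonal to $e$ and $f$ form a non-zero multiple of $V$. On $\mathcal B$ this skew-symmetrisation is determined by the Cotton tensor, so it has rank at most $n^3$. Hence $Z\mapsto BZ\bmod\mathcal B$ has rank at least $6n^3$. Since $B$ and the element of $\R^n\otimes\so(n)W$ have at most $n^2+n^3$ parameters, the claim follows.

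For (d), let $\delta(P)$, for $P\perp\fc W$, be the determinant of the Hessian of $\la\cdot,P\ra$ on the orbit $\SO(n)W$ at $W$. We claim that $\delta\not\equiv0$. Otherwise, consider the pairs $(W',P)$ with $W'$ in the orbit and $P\perp\fc W'$. They form a manifold of dimension $\dim\cW-1$. Near a point of maximal rank, its projection to $P$ has fibres of dimension $r\ge1$, and its image has an $(r+1)$-dimensional normal space. Differentiating $\la W',P\ra=0$ shows that the fibre lies in this normal space. So the orbit contains an arc of a great circle. Being real algebraic, it contains the whole circle, and so $-W$ lies in the orbit, a contradiction.

Let $U\subset(\fc W)^\perp$ be spanned by $3n$ generic vectors $P_i$, so that $\delta(P_i)\ne0$. The restrictions of $Z$ and of the symmetrised $\nabla^2W$ to $U$ can be prescribed freely in $\mathrm{Hom}(U,\R^n)$ and $\mathrm{Hom}(U,S^2\R^n)$. Indeed, by Lemma \ref{ranks}(2) a given relation $\sum\la q_i(\nabla)W,P_i\ra\equiv0$ determines one $P_i$ in terms of the others, whereas the $q_i$ have at most $3n^3$ parameters.

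Outside codimension $2n$, the kernel $U\cap\cN_x$ of $Z|_U$ is a graph over $2n$ of the $P_i$. The vanishing of $\delta$ on it is one non-trivial condition on each of the $2n$ columns of the graph. So, outside codimension $2n$, we find $n+1$ independent $P\in U\cap\cN_x$ with $\delta(P)\ne0$. The horizontal blocks of their Hessians can be prescribed independently. Hence all of these Hessians degenerate only in codimension $n+1$.

The last assertion follows from Thom's transversality theorem.
\end{proof}

Let $g$ be regular. Let $\dot W(h)$ be the derivative at $t=0$ of the components of the Weyl tensor of $g(1+th)$ in the frames $(1+th)^{-1/2}x$, and let $\Lambda h$ be its component in $\cN$. Diffeomorphisms and rescalings change $W$ by elements of $\sT$, so $\Lambda K=0$.

\begin{Proposition}\label{korn}
Let $g$ be regular on a closed manifold, and let $D$ be a smooth positive definite endomorphism of $\cN$. Then
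\[\cL_0=\Lambda^*D\Lambda+K(1+\Delta)K^*\]
is elliptic and invertible. Moreover, $\cO(g)=\Lambda^*F$ for a smooth section $F$ of $\cN$ that depends smoothly on parameters.
\end{Proposition}
\begin{proof}
Ellipticity follows from (a). Suppose $\Lambda h=0$, that is, $\dot W(h)=\xi W+Z_Y$. Correct the variation by the flow of $-Y$, a rotation of the frames and a conformal rescaling, so that the components of $W$ do not vary. If the frame then varies by $B$, the variation of $Z$ lies in $BZ+\R^n\otimes\so(n)W$, and it also lies in $\mathcal B$. By (b), $B$ is scalar, so $h=KY$. Hence $\cL_0$ is injective, and being self-adjoint it is invertible. Finally, solve $\cL_0h=\cO(g)$. Since $K^*\cO=0$ and $K^*\Lambda^*=0$, the second term of $\cL_0h$ vanishes.
\end{proof}

\section{A single neck}\label{sec:neck}
Let $\nu$ be small, $\iota(x)=\nu x/|x|^2$, $r=|x|=e^t$ and $T=\log(1/\nu)$. Put $N=\{\nu\le r\le1\}$ and $N'=\{\nu/2\le r\le2\}$. On these sets we use the cylinder metric $r^{-2}dx^2$. The symbol $T^C$ stands for a bound that is polynomial in $T$.

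For a conformal Killing field $X$, let $\mathrm{fl}_t(f,X)$ be the integral of $f(\partial_t,X)$ over the sphere $r=e^t$. Its $t$-derivative is a multiple of the integral of $\la K^*f,X\ra$. All fluxes of $\sO'k$ vanish: they are independent of $t$, and $\int\la\sO'k,K(\chi X)\ra=0$ for a step function $\chi(t)$. As a basis of conformal Killing fields we use the dilation, the rotations, the unit translations $v$ and their images $\iota_*v$. Their lengths are of order $1$, $1$, $1/r$ and $r/\nu$.

\begin{Lemma}\label{lin}
There is a linear operator $R:H^1(N)\to H^{n+1}(N')$ of norm at most $T^C$ such that
\[\|f-\sO'Rf\|_{H^1(N)}\le T^C\big(\|K^*f\|_{L^2(N)}+|f|_\partial\big).\]
Here $|f|_\partial$ is the largest flux of $f$ through a boundary sphere, for conformal Killing fields of unit size at that sphere.
\end{Lemma}
\begin{proof}
Extend $f$ with compact support to two collars of unit length outside $N$. The third derivatives of a vector field $Y$ are linear combinations of second derivatives of $KY$. So by Ne\v cas' lemma, $\|KY\|_{H^{-1}}$ controls $\|Y\|_{L^2}$ on a collar, modulo conformal Killing fields. Dually, $K^*:H^1_0\to L^2$ has a bounded right inverse on the annihilator of these fields. The moments of the divergence of the extension on a collar are boundary fluxes of $f$. Correcting on the collars, we obtain an extension $f'$ with $\|K^*f'\|\le C(\|K^*f\|_{L^2(N)}+|f|_\partial)$.

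The operators $\sO'+K(K^*K)^{n/2-1}K^*$ and $K^*K$ are elliptic and translation invariant on the cylinder. Their indicial families have meromorphic inverses, so they are invertible on the Sobolev spaces with weight $e^{t/T}$, with norm $T^C$; see \cite{LM}. Let $Rf$ be the solution of the first equation with right-hand side $f'$. Then $f'-\sO'Rf=K\zeta$ with $K^*K\zeta=K^*f'$, which gives the estimate.
\end{proof}

Let $u_1$ and $\check u_2$ be trace-free symmetric fields on the Euclidean ball $B_2$. Assume that they vanish to first order at $0$ and have $H^{n+1}$-norm at most $\kappa$, where $\kappa\le\nu^c$ for some fixed $c>0$. Let $(W_1,Z_1)$ and $(W_2,Z_2)$ be their values of $(W,Z)$ at $0$, and put
\[u_2=\iota^*\check u_2,\qquad\sd=\|\sO(u_1)\|_{H^1(B_1)}+\|\sO(\check u_2)\|_{H^1(B_1)}.\]

\begin{Proposition}\label{neck}
For small $\nu$ there are a field $k$ on $N'$ and a linear form $J$ on conformal Killing fields, depending weakly continuously on the data, such that $\sE=\sO(u_1+u_2+k)-\sO(u_1)-\sO(u_2)$ satisfies
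\begin{equation}\label{neckest}
\|k\|_{H^{n+1}(N')}\le T^C\kappa^2\nu^2,\qquad \|\sE\|_{H^1(N)}\le T^C(|J|+\nu^2\sd).
\end{equation}
With $\eta=T^C\nu^{7/2}+\nu\|\sE\|_{H^1(N)}$ we have, up to non-zero constant factors,
\begin{equation}\label{charges}
\begin{aligned}
J(\partial_t)&=\nu^2\la W_1,W_2\ra+\nu^3\beta(Z_1,Z_2)+O(\eta),\\
J(\xi)&=\nu^2\la\xi W_1,W_2\ra+O(\kappa^2\nu^3+\eta),\qquad \xi\in\so(n),\\
J(v)&=\nu^2\la Z_{1,v},W_2\ra+O(\nu^{-1/2}\eta),\\
J(\iota_*v)&=\nu^2\la W_1,Z_{2,v}\ra+O(\nu^{-1/2}\eta).
\end{aligned}
\end{equation}
\end{Proposition}
\begin{proof}
Let $a_j$ be the Taylor terms of $u_1$, and let $b_j$ be the pull-backs of those of $\check u_2$. In the Sobolev norms on a unit segment of the cylinder at radius $r$,
\[u_1=O(\kappa r^2),\qquad u_1-a_2-a_3-a_4=O(r^5),\qquad\sO(u_1)=O(r^{n/2}\sd).\]
The same holds for $u_2$, with $\nu/r$ in place of $r$. Write $\sE=\sO'k+e_0+\mathsf N(k)$, where $e_0$ is the value at $k=0$. Then $e_0=O(\kappa^2\nu^2)$ on each segment, and $\mathsf N$ has Lipschitz constant $O(\kappa)$ for $\|k\|\le\kappa$. So $f=-e_0-\mathsf N(Rf)$ has a unique small solution, and $k=Rf$ satisfies the first estimate. Weak continuity follows from uniqueness.

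Now $\sE=\sO'Rf-f$ has the same divergence and fluxes as $-f$. Hence Lemma \ref{lin} gives $\|\sE\|\le T^C(\|K^*\sE\|+|\sE|_\partial)$. By \eqref{bianchi}, on each segment
\[K^*\sE=O\big(\kappa(r^2+\nu^2r^{-2})\|\sE\|\big)+O\big(\nu^2(r^{n/2-2}+(\nu/r)^{n/2-2})\sd\big).\]
Choose $\chi\in C_c^\infty(-1,1)$ with $\int\chi=1$ and $\int\chi(t) e^{jt}dt=0$ for all integers $0<|j|\le7$. Define
\[J(X)=\int\chi(t+T/2)\,\mathrm{fl}_t(\sE,X)\,dt.\]
Integrating $K^*\sE$ from the middle of $N$ to its ends gives $|\sE|_\partial\le CT(|J|+\kappa\|\sE\|+\nu^2\sd)$. This proves \eqref{neckest}.

To compute $J$ we work near $r=\sqrt\nu$. There $a_j$ and $b_j$ have size $O(\nu^{j/2})$, and $k$ has size $T^C\nu^2$. Linear terms have no flux. Up to $T^C\nu^{7/2}|X|$, the remaining contributions are quadratic and cubic expressions in the $a_j$ and $b_j$, and the term $2Q(a_2+b_2,k)$. The flux of a homogeneous expression is a multiple of some $e^{jt}$, and $\chi$ removes it unless $j=0$. This leaves only the terms $2Q(a_i,b_j)$.

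Their fluxes are a fixed multiple of $\la\sO'b_j,\cL_Xa_i\ra$. To see this, smooth $b_j$ near the origin, and pair the quadratic part of \eqref{bianchi} with $X$ over a ball. Lemma \ref{pair} now gives the main terms in \eqref{charges}, the last one by symmetry.

It remains to treat $\varphi(t)=\mathrm{fl}_t(2Q(a_2,k),X)$; the term with $b_2$ is symmetric. As $\sO'a_2=0$, the quadratic part of \eqref{bianchi} expresses $\varphi'$ bilinearly in $a_2$ and
\[\sO'k=\sE-2Q(a_2,b_2)+O\big(T^C\nu^2(r+\nu/r)\big).\]
The middle term is independent of $t$. Its contribution to $\varphi'$ is a multiple of $e^{jt}$ with $j\in\{1,2,3\}$, whose primitive is removed by $\chi$. We integrate from $r=\nu$, where $\varphi=O(T^C\nu^4|X|)$. All other contributions are then $O(\eta|X|)$, with $|X|$ taken at $r=\sqrt\nu$.
\end{proof}

\section{Links and the balance of forces}\label{sec:links}
\subsection{Families of spheres and their links}
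Let $g$ be a regular metric on $S^n$. Choose a finite-dimensional space of symmetric tensors that maps onto the $4$-jets at every point, with non-zero kernel. Consider the metrics $g+v$, where $v$ runs through a small sphere about $0$ in this space. They are all regular. On the union of their frame bundles, the map $j$ has corank at most one and is a submersion almost everywhere. It takes each jet of $g$ at a point where it is a submersion. We call such points \emph{submersive}.

By Proposition \ref{generic}, countably many such families realise every regular jet at a submersive frame of either orientation. Let $S_m$ be the union of the first $m$ parameter spheres, and $E_m=S_m\times S^n$. We view sections of $\cN$ over $E_m$ as equivariant functions of frames.

Let $x$ be a positively and $y$ a negatively oriented frame, possibly of different metrics. We call $(x,y)$ \emph{balanced} if $W(y)\in\cN_x$ and $W(x)\in\cN_y$. For the two given metrics, this says that the function
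\[f=\la W(x),W(y)\ra,\]
defined on pairs of frames modulo $\SO(n)$, has a critical point with value $0$. We write these equations as $\phi(x,y)=0$. The map $\phi$ has fewer than $n^2$ components, and each is bilinear in $j(x)$ and $j(y)$. By Lemma \ref{ranks},
\begin{equation}\label{bilrank}
\text{the bilinear form $\tau\cdot\phi$ has rank at least $14n^2$ for every $\tau\ne0$.}
\end{equation}
A balanced pair over $E_m$ is a \emph{link} if
\begin{itemize}
\item the critical point of $f$ is non-degenerate,
\item $\beta:=\beta(Z(x),Z(y))\ne0$, and
\item $d_x\phi$ and $d_y\phi$ are surjective, where the metrics are varied as well.
\end{itemize}
Links modulo $\SO(n)$ form a manifold $\Sigma$. Both projections $\Sigma\to E_m$ are submersions, and $\Sigma\to S_m\times S_m$ is an immersion. We also consider links whose end $x$ lies on a fixed regular manifold $M$. For these we drop the condition on $d_x\phi$.

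\begin{Lemma}\label{core}
There is $m_0$ such that every frame $x$ with regular jet has submersive balanced partners $y$ over $E_{m_0}$ whose $W(y)$ fill a symmetric, non-empty open subset of $\cN_x$. Moreover, for each $x$ over $E_m$ or $M$, almost every submersive balanced partner forms a link with $x$.
\end{Lemma}
\begin{proof}
The jets of balanced partners form the linear space $\{W'\perp\sT_x,\ Z'_v\perp W\text{ for all }v\}$. Allowing arbitrary subspaces of the dimension of $\sT_x$ and arbitrary unit tensors $W$, we obtain a compact family of such spaces. By Proposition \ref{generic}, regular jets are dense in each of them. So each contains a jet $j$ such that $j$ and $-j$ are regular, and compactness gives $m_0$.

Each of the remaining conditions fails on a nowhere dense semialgebraic subset of this linear space. For non-degeneracy, take $W'=P$ as in (d), and make the Hessian in the directions of $y$ large by Lemma \ref{ranks}(2). For $\beta\ne0$ use (c). For $d_y\phi$ use (a) and Lemma \ref{ranks}(2). For $d_x\phi$ use \eqref{bilrank} and the fact that $j$ has corank at most one at $x$.
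\end{proof}

A \emph{density} will be a smooth, compactly supported, non-negative density $\rho$ on $\Sigma$. Give $S_m$ a smooth probability measure with equal mass on its components, and give $E_m$ the product with the Riemannian volumes. For a section $a$ of $\cN$ define the \emph{strain}
\[\str(a)=\la a(x),W(y)\ra+\la W(x),a(y)\ra .\]
Define the \emph{force} $\cF(\rho)$ and the operator $\cG_\rho$ by
\[\int_{E_m}\la\cF(\rho),a\ra=\int_\Sigma\str(a)\rho,\qquad\cG_\rho a=\cF(\str(a)\rho)=Da+\cT a.\]
Here $D\ge0$ is a smooth endomorphism of $\cN$, and $\cT$ collects the terms that involve $a$ at the other end. We call operators like $\cT$, whose kernel is a smooth multiple of $\delta(\phi)$ supported on a compact set of links, \emph{averaging operators}, and we include their adjoints. Let $\phi_\theta$ be obtained from $\phi$ by replacing the component $f$ with $f+\theta\beta$.

\begin{Lemma}\label{smooth}
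Averaging operators are bounded on $C^0$ and on $L^p$ for $1\le p\le\infty$, and they map $H^s$ to $H^{s+1}$ for every integer $s$. For $2\le p<\infty$ they are compact on $L^p$, and they vary continuously in norm when $\phi$ is replaced by $\phi_\theta$ with $\theta$ small.
\end{Lemma}
\begin{proof}
Both projections are submersions. This gives boundedness, and it allows us to lift vector fields, so it suffices to treat $s=0$. Write $\delta(\phi_\theta)$ as a multiple of $\int e^{i\tau\cdot\phi_\theta}d\tau$. By \eqref{bilrank}, the mixed Hessian of the phase has rank at least $14n^2-2$, uniformly for small $\theta$. H\"ormander's estimate \cite[Chapter IX]{St} bounds the $L^2$-norm of the operator with frequency $\tau$ by $C(1+|\tau|)^{1-7n^2}$. A derivative in $x$ or $\theta$ costs one factor $|\tau|$, and the integral over $\tau$ still converges. The statements on $L^p$ follow by interpolation with $L^\infty$.
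\end{proof}

\subsection{Rigidity}
\begin{Proposition}\label{rigid}
For some $m\ge m_0$, the only $\cN$-valued measure $a$ on $E_m$ with $\la a,\cF(\rho)\ra\ge0$ for all densities $\rho$ is $a=0$.
\end{Proposition}
\begin{proof}
\emph{Step 1: passing to the limit.} By Lemma \ref{core} there are finitely many densities $\rho_\alpha$, with $x$ over $E_m$ and $y$ over $E_{m_0}$, such that the fibre integrals $w_\alpha(x)=\int W(y)\rho_\alpha$ positively span $\cN_x$ for every $x$. Testing with $\psi(x)\rho_\alpha$, $\psi\ge0$, gives $\la a,w_\alpha\ra\ge-\cT_\alpha a$, for averaging operators $\cT_\alpha$ that only involve $a|_{E_{m_0}}$. Hence
\begin{equation}\label{dominate}
|a|\le C_m\sum\nolimits_\alpha|\cT_\alpha a|\quad\text{on }E_m.
\end{equation}
Iterating this and using Lemma \ref{smooth}, we see that $a$ is a function and that $\|a\|_{L^\infty(E_m)}\le C_m\|a\|_{L^2(E_{m_0})}$.

Suppose that there is a non-zero solution for every $m$. Normalise these solutions in $L^2(E_{m_0})$ and take a weak limit $a$ on $\bigcup E_m$. It is non-zero by \eqref{dominate} and the compactness of the $\cT_\alpha$. It satisfies $\str(a)\ge0$ on almost every link. We will show that $a=0$.

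\emph{Step 2: the strain vanishes.} Near a submersive frame, $W$ and $Z$ are part of a coordinate system. For a generic link $(x,y)$ there are submersive frames $\bar x$ and $\bar y$ with the opposite values of $(W,Z)$. By Fubini's theorem, for almost all choices the pairs $(x,y)$, $(\bar x,y)$, $(x,\bar y)$ and $(\bar x,\bar y)$ are links with non-negative strain. The four strains add up to zero, so $\str(a)=0$ almost everywhere. Then $Da=-\cT a$ for every density, and we can choose one with $D>0$ on $E_m$. By Lemma \ref{smooth}, $a$ is smooth. By continuity, $\str(a)=0$ on all balanced pairs of submersive frames.

\emph{Step 3: $a$ depends only on $W$.} Let $x$ and $x'$ be positive submersive frames with the same $W$. By Proposition \ref{generic}, a generic $P\perp\sT_x+\sT_{x'}$ equals $W(y)$ for a common balanced partner $y$. Hence $a(x)-a(x')\in\sT_x+\sT_{x'}$. For three generic such frames the spaces $\sT$ are independent modulo $\fc W$, by Lemma \ref{ranks}(2). So the component of $a(x)-a(x')$ in $\sT_x/\fc W$ does not depend on $x'$. It follows that
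\[a(x)\equiv\alpha(W(x))\mod\sT_x\]
for a smooth $\SO(n)$-equivariant map $\alpha$ on $\cW\setminus\cW_0$. Negative frames give a map $\alpha'$ in the same way. If $W,P\notin\cW_0$ and $P\perp\fc W$, then Proposition \ref{generic} provides a balanced pair with these Weyl tensors. Thus
\begin{equation}\label{polar}
\la\alpha(W),P\ra+\la W,\alpha'(P)\ra=0 .
\end{equation}

\emph{Step 4: $\alpha$ is trivial.} Apply \eqref{polar} to $W$, $W'$ and $W+W'$, with generic $P\perp\fc W+\fc W'$. This gives
\[\alpha(W+W')-\alpha(W)-\alpha(W')=\mathsf c(W,W+W')W+\mathsf c(W',W+W')W'\]
for a function $\mathsf c$ with values in $\fc$. By Lemma \ref{ranks}(1), the map $\fc^3\to\fc W+\fc W'+\fc W''$ is injective for generic arguments. So $\mathsf c$ is well defined and smooth on a dense open set. Expanding $\alpha(W+W'+W'')$ in two ways and comparing the coefficients of $W$, we find $\mathsf c(W,Y)+\mathsf c(Y,U)=\mathsf c(W,U)$ for generic $W,Y,U$.

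Fixing $U$, we get $\mathsf c(W,Y)=\zeta(Y)-\zeta(W)$ with $\zeta=-\mathsf c(\cdot,U)$. Then $\alpha(W)-\zeta(W)W$ is additive on generic pairs. Its differential is therefore constant, and it agrees generically with a linear map $L$. By equivariance, $(ALA^{-1}-L)W\in\fc W$ for all $A\in\SO(n)$ and $W\notin\cW_0$. The average of $ALA^{-1}$ is a scalar, by Schur's lemma. Hence $LW\in\fc W$, and so $\alpha(W)\in\fc W$. This means that $a=0$.
\end{proof}

From now on we fix this $m$ and write $S=S_m$ and $E=E_m$.

\begin{Proposition}\label{balance}
For every smooth section $F$ of $\cN$ over $E$ there is a density $\rho$ such that $\cF(\rho)=F$, $D>0$ and $\cG_\rho$ is injective. For every smooth section $F$ over a regular manifold $M$ there is a density $\rho^M$ on the links from $M$ to $E$ whose force on $M$ is $F$, and for which $D>0$ on $M$.
\end{Proposition}
\begin{proof}
By Lemma \ref{core} there is a density $\rho_*$ with $D>0$. By Lemma \ref{smooth}, $\cG_{\rho_*}$ is Fredholm of index zero on $C^0$, and solutions for smooth data are smooth. Its kernel consists of the sections with zero strain on the support of $\rho_*$. By Proposition \ref{rigid}, adding finitely many densities to $\rho_*$ removes this kernel. The forces of the densities $(1+\str(a))\rho_*$ with $|\str(a)|\le\frac12$ then contain all smooth sections in a $C^0$-neighbourhood of $\cF(\rho_*)$.

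By Proposition \ref{rigid} and the Hahn--Banach theorem, the cone of all forces is dense in $C^0$. Choose $\rho'$ with $\cF(\rho')$ close to $F-\cF(\rho_*)$. Then $\rho=\rho'+(1+\str(a))\rho_*$ is as required, for a suitable $a$. The assertion about $M$ follows from positive spanning and a partition of unity.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}
Choose a regular metric $g$ on $M$ that is close to $g_0$. We may also assume that on some open set the map $v\mapsto W(v,\cdot,\cdot,\cdot)$ is injective and its image does not contain the Cotton tensor.

By Propositions \ref{korn} and \ref{balance} there are densities $\rho$ and $\rho^M$ such that
\begin{equation}\label{equil}
\cO=c_0\Lambda^*\cF
\end{equation}
for every metric of the family $S$, with $\cF=\cF(\rho)$, and for $g$, with $\cF$ the force of $\rho^M$. Replacing a frame $y$ by $-y$ preserves links, strains and forces, and it reverses the sign of $\beta$. So we may assume that $\omega=2c_0/\beta$ is positive on the supports. From now on $\cG=D+\cT$ is the operator of the density $\omega\rho$; it is injective and $D>0$. On $M$ we take $D$ from $\omega\rho^M$.

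For small $\theta>0$, extend the densities to smooth families $\rho_\theta$ and $\rho_\theta^M$ on the nearby manifolds $\{\phi_\theta=0\}$. We continue to call their points links. Forces and $D$ change by $O(\theta)$, and $\cG_\theta\to\cG$ in norm on $L^p$. Put
\[\epsilon=\tfrac1{10n},\qquad\gamma=\tfrac\epsilon8,\qquad d=\theta^{(2+\epsilon)/n}\ \ll\ b=\theta^{3/(2n)}\ \ll\ l=\theta^{1/(n-4)} .\]
Then $\theta^{-\epsilon}b/l\le\theta^{2\gamma}$. All statements below are for sufficiently small $\theta$.

\subsection{A finite set of links}
Divide $S$ into $L\le\theta^{-C}$ sets $S_i$ of equal measure and diameter at most $\theta^{10}$, and pick a metric $g_i$ in each. The \emph{cells} are $(M,g)$ and the spheres $(S^n,g_i)$. Divide every cell into \emph{boxes} of diameter at most $b$ and volume comparable to $b^n$. We identify sections on the spherical cells with sections over $E$ that are constant along each $S_i$. For this we use fixed local trivialisations, at the price of relative errors $O(\theta^{10})$. Let $\bE$ be the operator of averaging over each set $S_i\times{}$box.

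Given a finite set of links, assign their ends to cells. For a box $V$ and a boxwise constant $a$, put
\[\hat\cF|_V=\frac{\theta^2}{|V|}\sum W(\text{other end}),\qquad
(\hat\cG a)|_V=\frac{\theta^2}{|V|}\sum\omega\,\str(a)\,W(\text{other end}),\]
summed over the ends in $V$ and projected to $\cN$. On the spheres we count here only links between spheres. On $M$, let $\hat D$ be the part of $\hat\cG$ that involves $a|_M$.

\begin{Lemma}\label{graph}
There is a finite set of links in the supports of $\rho_\theta$ and $\rho^M_\theta$ such that:
\begin{enumerate}
\item the ends on each cell are at least $10d$ apart, each box contains $O(\theta^{-1/2})$ ends, and each sphere has at most one link to $M$;
\item $\hat\cF=\cF+O(\theta^\gamma)$ on all cells, and $\hat D=D+O(\theta^\gamma)$ on $M$;
\item $\hat\cG\bE-\bE\cG\bE\to0$ in norm on $L^p(E)$, for each $2\le p<\infty$.
\end{enumerate}
\end{Lemma}
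\begin{proof}
Draw $\lfloor L\theta^{-2}\int\rho_\theta\rfloor$ links with law proportional to $\rho_\theta$, and $\lfloor\theta^{-2}\int\rho^M_\theta\rfloor$ links with law proportional to $\rho^M_\theta$, all independently. The expected number of ends in a box is $O(\theta^{-1/2})$, and there are at most $\theta^{-C}$ boxes. Bernstein's inequality gives the count and (2), with probability tending to one. Its matrix version \cite{Tr} gives (3) on $L^2$, as the summands have norm $O(\theta^{1/2})$. Interpolation with the bound on $L^\infty$ gives (3) on $L^p$.

The links with a given end have positive dimension and immerse into $S$. So, given one end, the other lies on a specified sphere with probability $O(\theta^{10})$. In particular, with high probability no sphere has two links to $M$.

Now delete every link that has both ends on one cell, or an end within $10d$ of an end of another link. It suffices to show that every box loses $O(\theta^{\gamma-1/2})$ ends. Consider $q$ links with an end in a box $V$; if $V$ is spherical we ignore the possible link to $M$. Call one of them \emph{crowded} if it has both ends on one cell, or an end within $20d$ of an end of another of the $q$ links. Suppose all $q$ links are deleted.

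If at least $q/2$ are crowded, then in a suitable order at least $q/4$ have both ends on one cell or come close to an earlier one. Each such event has conditional probability $O((d/b)^n+\theta^{10})=O(\theta^{1/2})$. Otherwise at least $q/4$ distinct further links must have an end within $10d$ of specified points. The expected number of links near a given point is $O(\theta^{-2}d^n)=O(\theta^\epsilon)$. So the expected number of deleted $q$-tuples is at most $C_q\theta^{-q/2+\epsilon q/4}$. Markov's inequality with a large $q$, summed over all boxes, finishes the proof.
\end{proof}

\subsection{The linear operator}
Choose $\Gamma$ of order $n-2$ such that $\mathcal A=\sO'+K\Gamma K^*$ has principal symbol $|\xi|^n$. On each cell put $\cL=\theta\mathcal A+\cL_0$ and
\[\|h\|_X=\|(1+l^2\Delta)h\|_{W^{2,p}},\qquad\|f\|_Y=\|(1+l^2\Delta)^{-(n-6)/2}f\|_{W^{-2,p}} .\]
We fix $p>n$ so large that $l^{-n/p}L^{1/p}\le\theta^{-\gamma/20}$. Let $\mathcal M$ be a mollifier at scale $b$ on each sphere, and put $\tilde\cT=\mathcal M\bE\cT\bE$. Define $\mathbf L=\cL$ on $M$ and $\mathbf L=\cL+\Lambda^*\tilde\cT\Lambda$ on the union of the spheres.

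\begin{Lemma}\label{inverse}
The operators $\cL:X\to Y$ on each cell and $\mathbf L:L^p(S;X)\to L^p(S;Y)$ have inverses that are bounded independently of $\theta$.
\end{Lemma}
\begin{proof}
The leading symbol of $\cL$ is $\theta|\xi|^n$ plus a positive definite symbol of order four. So $\cL$ is uniformly elliptic for the weight $\la\xi\ra^4\la l\xi\ra^{n-4}$, and the usual parametrix gives $\|h\|_X\le C(\|\cL h\|_Y+\|h\|_{L^p})$. The last term can be dropped by compactness, since $\cL_0$ is injective. As $\cL$ has index zero, it is uniformly invertible.

The operators $R_\theta=\Lambda\cL^{-1}\Lambda^*$ are uniformly bounded on $L^p(E)$. They converge to $R_0=\Lambda\cL_0^{-1}\Lambda^*$ on smooth sections, hence strongly. Since $\cT$ is compact, $\tilde\cT\to\cT$ and $R_\theta\tilde\cT\to R_0\cT$ in norm. It remains to see that $1+R_0\cT$ is injective. An element of its kernel has the form $\Lambda h$ with $\Lambda^*\cG\Lambda h+K(1+\Delta)K^*h=0$. Pairing with $h$ gives $\Lambda h=0$, because $\cG$ is non-negative and injective.
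\end{proof}

\subsection{Gluing}
The unknowns are trace-free fields $h$ on the cells, with
\begin{equation}\label{set}
\|h\|_{L^p(S;X)}\le\theta^{1+0.75\gamma},\qquad\|h|_M\|_X\le\theta^{1+0.6\gamma},\qquad\|h\|_{H^{n+1}}\le\theta^{-0.1}\text{ on each cell},
\end{equation}
and two parameters for each link $e$. The first is a pair of frames $z_e$ modulo $\SO(n)$, in a coordinate ball of radius $\theta^{0.8}$ about the link. The second is a number $t_e\in[-1,1]$. These unknowns form a weakly compact convex set. By Sobolev embedding and the choice of $p$,
\begin{equation}\label{sup}
\|h\|_{C^2}+l\|h\|_{C^3}\le C\theta^{1+0.7\gamma}\text{ on the spheres},\qquad\le C\theta^{1+0.55\gamma}\text{ on }M.
\end{equation}
Let $\hat g$ be the cell metric multiplied by $1+h$. Define the size of the neck by
\begin{equation}\label{size}
\lambda_e=\theta-\str_e(\Lambda h)/\beta_e+\theta^{1.3}t_e .
\end{equation}

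At the two ends of $z_e$ take coordinates adapted to the corresponding $\hat g$-orthonormal frames, in which $\hat g$ is Euclidean to first order. We obtain them from fixed smooth charts by quadratic polynomials, and we rescale them by $d$. Then $[\hat g]$ is given on the two balls $B_2$ by fields $u_1$ and $\check u_2$. In these coordinates $h$ has $H^{n+1}$-norm $O(\theta^{0.9})$. Hence Proposition \ref{neck} applies with
\[\kappa=Cd^2,\qquad\nu=\lambda_e/d^2,\qquad\sd=O(\theta^{0.9}).\]
The Weyl data in \eqref{charges} are $d^2W$ and $d^3Z$.

Let $\hat f$ be the function $f$ for the metrics $\hat g$. At the link we have $df=O(\theta^{10})$ and $f+\theta\beta_e=O(\theta^{10})$, and the Hessian $H_e$ is uniformly non-degenerate. By \eqref{sup} and \eqref{size},
\[d\hat f(z_e)=H_ez_e+O(\theta^{0.9}),\qquad\hat f(z_e)+\lambda_e\beta_e=\theta^{1.3}\beta_et_e+O(\theta^{1.6}).\]
Inserting this in \eqref{neckest} and \eqref{charges}, we first get
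\begin{equation}\label{Esmall}
\|\sE\|_{H^1(N)}\le\theta^{2.75}.
\end{equation}
Then divide the components of $J$ by $\lambda_e^2$, or by $\lambda_e^2d$ for $v$ and $\iota_*v$. Using $d^{-7}\le\theta^{-0.141}$, we see that $J=0$ is equivalent to equations of the form
\begin{equation}\label{neckeq}
H_ez_e=O(\theta^{0.85}),\qquad\theta^{1.3}\beta_et_e=O(\theta^{1.35}).
\end{equation}
Solving for $z_e$ and $t_e$ on the left gives a map that sends these parameters back into their ranges.

Next we define the effect of a neck on the cell; the two ends are treated alike. Let $\chi_0$ be a cut-off that equals $1$ for $\frac12\le r\le1$ and is supported in $\frac14<r<2$. Let $\chi_1$ vanish for $r\le\frac23$ and equal $1$ for $r\ge\frac34$. Let $\bar g$ be the modification of $\hat g$ given by $u_1+\chi_0w$, where $w=u_2+k$. Put
\[\sigma=\chi_1\big(\cO(\bar g)-\cO(\hat g)\big),\]
and let $\Phi$ be the trace-free part of $\cO(\hat g)+\sum\sigma$, summed over all ends on the cell. In the rescaled chart $\|w\|_{H^{n+1}}=O(\theta^2d^{-2})$ on the support of $\chi_0$. Since there are $O(\theta^{-2})$ disjoint balls on a cell,
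\begin{equation}\label{sigmatop}
\big\|\textstyle\sum\sigma\big\|_{H^1}\le C\theta\,d^{-n/2-3}\le\theta^{-0.07}.
\end{equation}

\begin{Lemma}\label{source}
On every cell,
\[\theta\sum\sigma=-\theta c_0\Lambda^*\cF+\Lambda^*\hat\cG\bE\Lambda h+O(\theta^{1+\gamma})\quad\text{in }Y.\]
\end{Lemma}
\begin{proof}
Let $\psi$ be a test field. For an end with partner frame $y$, let $B$ be the ball of radius $3d$ about it, and put
\[[\psi]=d^{-n}\int_B\Big(|\psi|+|\nabla\psi|+\sum_{j=2}^{n/2+1}l^{j-2}|\nabla^j\psi|\Big).\]
With $(\cdot)_B$ denoting the mean over $B$, we claim that
\begin{equation}\label{dipole}
\int\la\sigma,\psi\ra=-c_0\lambda_e^2\la W(y),(\Lambda\psi)_B\ra+O(\theta^2d/l)[\psi].
\end{equation}
In the rescaled chart, use the averaged Taylor polynomial to write $\psi=\cL_Y\hat g+a+\psi'$ modulo multiples of $\hat g$. Here $Y$ is a polynomial of degree at most two with $Y(0)=0$ and size $O([\psi])$. The field $a$ is homogeneous quadratic of size $O(d^2[\psi])$, and $\|\psi'\|_{L^2}\le Cd^3l^{-1}[\psi]$. The contribution of $\psi'$ is within the error in \eqref{dipole}.

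Both obstruction tensors in $\sigma$ are trace-free and divergence-free for their own metrics. Integrating by parts, the contributions of $\cL_Y\hat g$ and of the trace are bounded by $C[\psi]$ times
\[\|w\|\,\|\cO(\bar g)\|+\|\sE+\sO(u_2)\|_{L^2(\operatorname{supp}d\chi_1)}=O(\theta^{2.7}),\]
by \eqref{Esmall}. Finally, $w=b_2$ up to a relative error $O(T^Cd^2)$ on the support of $\chi_0$, where $b_2$ is as in the proof of Proposition \ref{neck}. The total pairing of $\sO'$ of a compactly supported field with $a$ is zero. So the contribution of $a$ is $-\la\sO'b_2,a\ra$, up to an admissible error. Now use Lemma \ref{pair}, and note that $W(y)$ is within $O(\theta)$ of $\cN$. This proves \eqref{dipole}.

The balls are disjoint, so $\theta^2\sum[\psi]\le C\theta^{-\epsilon}\|\psi\|_{Y^*}$. By Poincar\'e's inequality, replacing the means over balls by the means over boxes changes the sum by $O(\theta^{-\epsilon}b/l)\|\psi\|_{Y^*}$. By \eqref{sup} and \eqref{size},
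\[-c_0\lambda_e^2=-c_0\theta^2+\theta\,\omega_e\,\str_e(\bE\Lambda h)+O(\theta^{2+\gamma}).\]
The lemma now follows from Lemma \ref{graph}(1) and (2). The one link from a sphere to $M$ changes the force on a box of that sphere only by $O(\theta^{1/2})$.
\end{proof}

\subsection{The fixed point}
We update $z_e$ and $t_e$ by \eqref{neckeq}, and we replace $h$ by
\[h'=h-\mathbf L^{-1}\big(\theta\Phi+K(\theta\Gamma+1+\Delta)K^*h\big).\]
Let $\mathcal R$ be the remainder in \eqref{tame}, so that $\|\mathcal R\|_{H^1}\le\theta^{0.9}$. With $\tilde\cT=0$ on $M$,
\begin{equation}\label{update}
\mathbf Lh'=\Lambda^*(D+\tilde\cT)\Lambda h-\theta\big(\sO(0)+\mathcal R+\textstyle\sum\sigma\big).
\end{equation}
By Sobolev embedding, $\|\mathcal R\|_Y\le Cl^{-n/2}\|\mathcal R\|_{L^2}\le\theta^{0.3}$. By Lemma \ref{source} and \eqref{equil}, the right-hand side of \eqref{update} therefore equals
\[\Lambda^*(D+\tilde\cT-\hat\cG\bE)\Lambda h+O(\theta^{1+\gamma})\quad\text{in }Y.\]
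By \eqref{sup}, $D\Lambda h=\bE D\bE\Lambda h+O(\theta^{1+\gamma})$. So on the spheres Lemmas \ref{graph}(3) and \ref{inverse} give
\[\|h'\|_{L^p(S;X)}\le o(1)\|h\|_{L^p(S;X)}+C\theta^{1+\gamma}.\]
On $M$ we use Lemma \ref{graph}(2), and we bound the terms that come from the spheres by \eqref{sup}. This gives $\|h'|_M\|_X\le C\theta^{1+0.7\gamma}$.

Applying the elliptic estimate for $\mathcal A$ to \eqref{update} and using \eqref{sigmatop}, we get on each cell
\[\|h'\|_{H^{n+1}}\le C\big(\theta^{-1}\|h\|_{H^5}+\theta^{-1}\|h'\|_{H^5}+b^{-3}+\theta^{-0.07}\big).\]
Interpolating $H^5$ between $L^2$, where both fields are $O(\theta)$, and $H^{n+1}$ yields $\|h'\|_{H^{n+1}}\le C\theta^{-0.07}$. Hence $h'$ satisfies \eqref{set}. The map is weakly continuous, so it has a fixed point by the Schauder--Tychonoff theorem. There $J=0$ on every neck, and $\Phi=K\zeta$ on every cell for some vector field $\zeta$.

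We claim that $\Phi=0$. Since $J=0$, \eqref{neckest} shows that in the rescaled charts
\[\|\cO(\bar g)-\cO(\hat g)\|_{H^1(1/2\le r\le1)}\le\nu\,\sd .\]
It follows that $\sd$ is bounded by a constant times the sum of the $H^1$-norms of $\Phi$ on the two balls $B_1$ of the neck. Outside the balls of radius $\frac34$, the tensor $\cO(\hat g)+\sum\sigma$ equals $\cO(\bar g)$. Inside them it equals $\cO(\hat g)$, up to $O(\nu\sd)$. Both $\bar g$ and $\hat g$ are $O(\theta)$-close to the cell metric in $C^1$. So \eqref{bianchi} gives
\[\sum_{\text{cells}}\|K^*\Phi\|_{L^2}^2\le\theta\sum_{\text{cells}}\|\Phi\|_{H^1}^2 .\]
On the other hand, $\|K\zeta\|_{H^1}\le C\|K^*K\zeta\|_{L^2}$ by ellipticity. Thus $\Phi=0$. Then $\sd=0$, and $\sE=0$ by \eqref{neckest}.

\subsection{Conclusion}
Remove the rescaled balls of radius $\frac12$ from the cells, and insert the necks $N$ with the conformal classes given by $u_1+u_2+k$. These agree with $[\bar g]$ for $\frac12\le r\le1$ at both ends. We obtain a closed manifold with a conformal structure of class $H^{n+1}$ and $\cO=0$. The two frames of a link have opposite orientations, so the manifold is oriented. Its component containing $M$ is obtained from $M$ and standard spheres by connected sums and self-connected sums. It is therefore diffeomorphic to $M_k$ for some $k$.

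For a local scalar-flat representative in harmonic coordinates, $\cO=0$ is a quasilinear elliptic system with leading term $\Delta^{n/2}g_{ij}$; see \cite{Hel}. Hence the structure is smooth in these coordinates. They form a smooth atlas that is $C^4$-compatible with the original one, so the diffeomorphism type is unchanged. This proves (1).

The balls in $M$ have radius $O(d)$ and total volume $O(\theta^{-2}d^n)=O(\theta^\epsilon)$. Outside them the metric is $g(1+h)$, and $\|h\|_{C^3}\to0$ by \eqref{sup}. This proves (3).

If the conformal holonomy algebra were proper, then locally on a dense open set $c$ would contain an Einstein metric or a product of Einstein metrics \cite{Arm,AL}. Such metrics have vanishing Cotton tensor. By the transformation law of the Cotton tensor, every metric in $c$ would then have Cotton tensor of the form $W(v,\cdot,\cdot,\cdot)$ on that set. Our choice of $g$ excludes this on an open subset of $M$, by a condition that is open in $C^3$. For small $\theta$ the balls do not cover this subset. This proves (2).\qed

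\end{document}
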